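\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fix}{\operatorname{Fix}}
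\newcommand{\IndCoh}{\operatorname{IndCoh}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\lra}{\longrightarrow}

\title[The GGP model is represented by the $L$-sheaf]
{The Gan--Gross--Prasad model for general linear groups is represented by the $L$-sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
D.~Prasad has compared Ext branching laws with the cohomology of coherent sheaves. For the restriction from $\GL_{n+1}$ to $\GL_n$ over a $p$-adic field, we turn this comparison into an isomorphism. We prove that, under the categorical local Langlands embedding, the $L$-sheaf of the tensor product represents the Schwartz space of the Gan--Gross--Prasad variety. The result holds for every $n$ and in every Bernstein block. It is the part of the local period conjecture of relative Langlands duality that concerns representations of the group itself. In particular, all Ext branching spaces of all irreducible representations are computed on the stack of L-parameters.
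\end{abstract}

\maketitle

\textit{Keywords}: Branching laws, Ext spaces, stack of L-parameters, relative Langlands duality

\vskip 5pt

\textit{2020 Mathematics subject classification}: 11F70, 11S37, 22E50

\section{Problem and set up}

Fix a finite extension $F$ of $\mathbb{Q}_p$ with residue field of order $q$, and put $G_m=\GL_m(F)$. For irreducible smooth representations $\pi$ of $G_{n+1}$ and $\sigma$ of $G_n$, the Gan--Gross--Prasad model $\Hom_{G_n}(\pi,\sigma)$ is the first of the spaces
\[
    \Ext^i_{G_n}(\pi,\sigma),\qquad i\geq 0.
\]
Prasad \cite{Pra18,Pra23} proposed that these spaces behave like the cohomology of a coherent sheaf: their Euler characteristic should obey a Riemann--Roch theorem, and temperedness should imply a Kodaira vanishing theorem. The vanishing was proved by Chan--Savin \cite{CS21} for general linear groups and by R.~Chen \cite{Chen} for orthogonal and unitary groups. For general linear groups, Chan extended it to standard modules \cite{Chan23} and determined the Hom spaces of all irreducible representations \cite{ChanQ}, and Qadri \cite{Qad} studied the higher Ext spaces for representations of Arthur type. These results support the analogy, but they do not provide the sheaf. Our aim is to identify it.

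\vskip 5pt

Put $G=G_{n+1}\times G_n$, and let $H\simeq G_n$ be the diagonal subgroup. All of the above spaces are determined by the single $G$-representation
\[
    S=C_c^\infty(H\backslash G).
\]
Let $\cX$ be the stack over $\C$ of pairs $(V,W)$ of Weil--Deligne representations of $F$ of dimensions $n+1$ and $n$. Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} constructed a fully faithful functor
\[
    \LL: D(G)\lra \IndCoh(\cX)
\]
on the derived category of smooth representations, lifting the local Langlands correspondence. We write $\LL^R$ for its right adjoint. Our normalization is given in Section \ref{SS:LLC}.

\vskip 5pt

Relative Langlands duality \cite{BZSV} proposes a sheaf to go with $S$. Let $U$ be the bundle on $\cX$ of inertia invariants in $V\otimes W\otimes\nu^{1/2}$. It carries a geometric Frobenius $\Phi$ and a monodromy operator $N$. The Weil--Deligne cohomology of $V\otimes W\otimes\nu^{1/2}$ is the total complex $C^\bullet$, in degrees $0,1,2$, of the square
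\begin{equation}\label{E:Square}
\begin{CD}
U @>{1-\Phi}>> U\\
@V{N}VV @VV{N}V\\
U @>{1-q\Phi}>> U.
\end{CD}
\end{equation}
Let $p:\cY=\Spec\Sym\left((C^\bullet)^\vee\right)\to\cX$ be its total space. This derived stack classifies pairs $(V,W)$ together with a morphism $W^\vee\to V\nu^{1/2}$. Over a Frobenius semisimple point, the dimension of the fiber is the order of the pole of $L(s,V\otimes W)$ at $s=\frac12$. The \emph{$L$-sheaf} is the direct image of the dualizing complex,
\[
    \cL=p_*\omega_{\cY}\in\IndCoh(\cX).
\]

\begin{Thm}\label{T:Main}
There is an isomorphism $\LL^R(\cL)\simeq S$ in $D(G)$, unique up to a unit of the Bernstein center. Thus
\[
    \RHom_{\cX}\left(\LL(\Pi),\cL\right)\simeq \RHom_G(\Pi,S),
\]
functorially in $\Pi\in D(G)$.
\end{Thm}

For an irreducible representation $\pi$, let $\widehat{\pi}$ be its Zelevinsky--Aubert dual, and let $d(\pi)$ be the number of factors in its supercuspidal support.

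\begin{Cor}\label{C:Branching}
Let $\pi$ be an irreducible representation of $G_{n+1}$, and let $i\in\mathbb{Z}$.
\begin{enumerate}
\item For every irreducible representation $\sigma$ of $G_n$,
\[
    \Ext^i_{G_n}(\pi,\sigma)^*\simeq
    \Ext_{\cX}^{d(\pi)+d(\sigma)-i}\left(\LL(\widehat{\pi}^\vee\boxtimes\widehat{\sigma}),\cL\right).
\]
\item For every smooth representation $\sigma$ of $G_n$, and functorially in $\sigma$,
\[
    \Ext^i_{G_n}(\sigma,\pi)\simeq
    \Ext_{\cX}^{d(\pi)+i}\left(\LL(\widehat{\pi}^\vee\boxtimes\sigma),\cL\right).
\]
In particular, $\cL$ determines the whole restriction $\pi|_{G_n}$.
\end{enumerate}
\end{Cor}

\begin{Rmk}
\,
\begin{enumerate}
\item Following Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV} and Feng--Wang \cite{FW}, Takaya--Lin \cite{TL} formulated a conjecture matching $L$-sheaves with period sheaves on the stack $\mathrm{Bun}_G$ of Fargues--Scholze. They verified it for the Iwasawa--Tate and Hecke periods, assuming the categorical correspondence for $\GL_2$. Our theorem is the statement that this conjecture predicts at the trivial bundle, with $\LL$ in the role of the categorical correspondence. It is unconditional and holds in every rank. We prove nothing about the other strata of $\mathrm{Bun}_G$. These are why the theorem is stated with $\LL^R$: we do not claim that $\LL(S)\simeq\cL$.

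\vskip 5pt

\item The closest results for loop groups are the mirabolic Satake equivalence \cite{BFGT} and the Iwahori level picture of Finkelberg--Ginzburg--Travkin \cite{FGT}. Theorem \ref{T:Main} has no restriction on ramification.

\vskip 5pt

\item By Corollary \ref{C:Branching}, Prasad's Euler--Poincar\'e characteristic is, up to sign, an Euler characteristic on $\cX$, and the theorem of Chan--Savin is a vanishing theorem on $\cX$. We do not get a new proof of that theorem, since \cite{Chan23} is one of our inputs.

\vskip 5pt

\item We do not treat orthogonal and unitary groups. For them the dual symplectic representation has in general no polarization stable under the L-group, and both halves of our proof use one.
\end{enumerate}
\end{Rmk}

We shall embed both sides of Theorem \ref{T:Main} in the Gelfand--Graev representation. In each block the Jacquet module of that representation is a Laurent polynomial ring, so two ideals have to be compared. Both turn out to be the ideal of the same arrangement of translated subtori of codimension two. On the spectral side we stratify a space of matrices by Borel orbits, and a contracting cocharacter removes the infinitesimal directions normal to each stratum. On the automorphic side we use Chan's theorem to filter $S$ by families of standard modules, and Rankin--Selberg $L$-factors determine how the layers are glued.

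Vanishing conditions of this shape are the wheel conditions of Feigin--Odesskii. The method of analyzing them by successive specializations comes from the theory of shuffle algebras \cite{FHHSY,Neg}, and their interpretation as support conditions is due to Zhao \cite{Zhao}. The filtration by standard modules rests on the work of Kato \cite{Kato}.

\vskip 5pt

Here are our remaining conventions. We write $\nu=|\det|_F$, and use the same letter for the corresponding character of the Weil group $W_F$. Parabolic induction, written $\times$ or $\Ind_P$, and Jacquet functors are normalized, and are taken with respect to upper triangular parabolic subgroups. Fiber products and zero loci are derived. For ind-coherent sheaves we refer to \cite{GR}. Every connected stack below is the quotient of a derived scheme, almost of finite type over $\C$, by an affine algebraic group. So global sections commute with colimits \cite{DG}.

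\vskip 10pt

\section{Preparations for the proofs}

It suffices to prove Theorem \ref{T:Main} one Bernstein block at a time. We fix a block $\fs$ of $G$. Until the end of Section \ref{S:Aut}, the letters $S$ and $\cW$ denote the $\fs$-components of $C_c^\infty(H\backslash G)$ and of the compactly induced Gelfand--Graev representation, and $\cX$ denotes the connected component attached to $\fs$.

\subsection{Jacquet modules}

The block is given by pairwise inertially inequivalent supercuspidal representations $\rho$ and integers $a_\rho,b_\rho\geq0$. A supercuspidal support in $\fs$ consists, for each $\rho$, of $a_\rho$ unramified twists of $\rho$ on $G_{n+1}$ and $b_\rho$ unramified twists of $\rho^\vee$ on $G_n$. We order the $\rho$'s, and let $P$ be the resulting standard parabolic subgroup of $G$.

Let $r_\rho$ be the number of unramified characters fixing $\rho$, and put $q_\rho=q^{r_\rho}$. We record $\rho\nu^s$ and $\rho^\vee\nu^s$ by the number $q_\rho^{-s}$. The relevant supercuspidal representations $\tau_t$ of the Levi subgroup of $P$ are then parametrized by the points $t$ of a torus $T$, with coordinates $x_{\rho,i}$ for $1\leq i\leq a_\rho$ and $y_{\rho,j}$ for $1\leq j\leq b_\rho$. Their block is equivalent to the category of $\C[T]$-modules. We denote by $\Jac$ the Jacquet functor along $P$, followed by the projection to this block. It is exact and faithful on $\fs$, and
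\begin{equation}\label{E:Frob}
    \Hom_G\left(M,\Ind_P\tau_t\right)=\Hom_{\C[T]}\left(\Jac M,\C_t\right).
\end{equation}
The center $\fZ$ of $\fs$ is the ring of symmetric elements of $\C[T]$.

We shall drop $\rho$ from the notation. Coordinates that occur in the same expression belong to the same $\rho$, and $\sq$ stands for $q_\rho$. Put
\[
    u_{ij}=\sq^{-1/2}x_iy_j,\qquad D=\prod_\rho\prod_{i,j}\left(1-\sq u_{ij}\right)\in\fZ.
\]

\begin{Def}
A \emph{wheel} is a subvariety of $T$ of one of the forms
\[
    \left\{u_{ij}=\sq u_{i'j}=1\right\}\ \text{ with } i'<i,\qquad
    \left\{u_{ij}=\sq u_{ij'}=1\right\}\ \text{ with } j'<j.
\]
We denote by $\fw\subset\C[T]$ the ideal of functions that vanish on every wheel.
\end{Def}

\subsection{Categorical local Langlands correspondence}\label{SS:LLC}

The L-parameter of $\rho$ is induced from a representation $\rho_0$ of $W_{F_\rho}$ that is irreducible on inertia, where $F_\rho/F$ is unramified of degree $r_\rho$. The universal parameters on $\cX$ have the form
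\[
    V=\bigoplus_\rho\Ind_{W_{F_\rho}}^{W_F}\left(\rho_0\otimes V_\rho\right),\qquad
    W=\bigoplus_\rho\Ind_{W_{F_\rho}}^{W_F}\left(\rho_0^\vee\otimes W_\rho\right).
\]
Here $V_\rho$ and $W_\rho$ are Weil--Deligne representations of $F_\rho$, trivial on inertia, of dimensions $a=a_\rho$ and $b=b_\rho$. In this way $\cX$ is the product over $\rho$ of the stacks
\[
    \big\{(\phi,N)\in\widehat{G}_\rho\times\operatorname{Lie}\widehat{G}_\rho~\big|~\sq\operatorname{Ad}(\phi)N=N\big\}\big/\widehat{G}_\rho,
    \qquad \widehat{G}_\rho=\GL_a(\C)\times\GL_b(\C).
\]
By Shapiro's lemma, $C^\bullet$ is the direct sum of the analogous complexes for the representations $V_\rho\otimes W_\rho\otimes\nu^{1/2}$ of the fields $F_\rho$. So $\cY$ is also a product over $\rho$.

Let $B=TB_u$ be the upper triangular Borel subgroup of $\prod_\rho\widehat{G}_\rho$, and let $\fb\supset\fn$ be the Lie algebras of $B\supset B_u$. The same equations with $(\phi,N)\in B\times\fn$, modulo $B$, define a derived stack $\cX_B$. It comes with a proper map $\beta:\cX_B\to\cX$ and a map $\cX_B\to T$. The sheaf $\beta_*\cO$ is the coherent Springer sheaf. Its derived endomorphism algebra is a tensor product of affine Hecke algebras, whose module category is $\fs$, and this defines $\LL$ \cite[Sects. 4 and 5]{BCHN}. We use only the following two properties.
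\begin{itemize}
\item[(\textbf{L.1})] For $\mathcal{F}\in\IndCoh(\cX)$ there is a natural $\C[T]$-linear isomorphism
\[
    \Jac\LL^R(\mathcal{F})\simeq\RHom\left(\beta_*\cO,\mathcal{F}\right)=\RG\big(\cX_B,\beta^!\mathcal{F}\big).
\]
\item[(\textbf{L.2})] $\LL^R(\omega_{\cX})\simeq\cW$.
\end{itemize}
The first is the adjoint form of the compatibility with parabolic induction. The second combines the identification of $\RHom(\beta_*\cO,\omega_{\cX})$ with the antispherical module \cite[Sect. 4]{BCHN} and that of $\cW$ with the antispherical module \cite{CS19}. Conventions in the literature differ by opposite parabolic subgroups and contragredients. Ours are fixed by (\textbf{L.1}) and (\textbf{L.2}); compare \cite{Hel}.

\subsection{Standard modules}\label{SS:Std}

Let $\fs^\vee$ be the contragredient block. Taking vectors fixed by a small enough congruence subgroup, we identify $\fs^\vee$ with the category of left modules over an algebra $\cH$. Using $g\mapsto g^{-1}$, we identify $\fs$ with the category of right $\cH$-modules. Then $\cH$ is a finite $\fZ$-algebra. For $\Pi$ in $\fs^\vee$ we have
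\[
    \Tor_i^{\cH}(S,\Pi)=H_i(H,\Pi),\qquad \cW\otimes_{\cH}\Pi=\Wh(\Pi),
\]
where $\Wh$ is the exact functor of Whittaker coinvariants. The module $\cW$ is finitely generated by \cite{CS19}. So is $S$, because this holds for every spherical pair with finite multiplicities \cite[Thm. E]{AAG}.

A \emph{standard datum} is a pair of sequences $\delta=(\delta_1,\dots,\delta_k;\delta'_1,\dots,\delta'_l)$ of essentially square integrable representations, in each of which no segment precedes a later one \cite{Zel}, such that the standard module
\[
    I(\delta)=\left(\delta_1\times\cdots\times\delta_k\right)\boxtimes\left(\delta'_1\times\cdots\times\delta'_l\right)
\]
lies in $\fs^\vee$. We always list the inertial classes in the order fixed above. The space $\Wh(I(\delta))$ has dimension one. We need three results on standard modules.

\begin{Thm}[{\cite[Thm. 1.1]{Chan23}}]\label{T:Chan}
The space $H_i(H,I(\delta))$ has dimension one for $i=0$, and vanishes for $i>0$.
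\end{Thm}

\begin{Thm}[{\cite[Sects. 2, 8 and 9]{JPSS}}]\label{T:JPSS}
Let $N_n\subset G_n$ be the upper unitriangular subgroup. As $\mathsf{W}$ runs over the Whittaker functions of $I(\delta)$, the integrals
\[
    Z(s,\mathsf{W})=\int_{N_n\backslash H}\mathsf{W}(h)\,\nu(h)^{s-\frac12}\,dh
\]
span the fractional ideal of $\C[q^{\pm s}]$ generated by $L(s,\delta)=\prod_{\alpha,\gamma}L(s,\delta_\alpha\times\delta'_\gamma)$. If the segment of $\delta_\alpha$ is at least as long as that of $\delta'_\gamma$, then
\[
    L(s,\delta_\alpha\times\delta'_\gamma)=\prod_{\rho'}L(s,\rho^+\times\rho'),
\]
where $\rho^+$ is the member of the first segment with the largest exponent, and $\rho'$ runs over the second segment. Otherwise the symmetric formula holds. Finally $L(s,\rho\times\rho^\vee)=(1-q_\rho^{-s})^{-1}$, and $L(s,\rho\times\rho')=1$ unless $\rho'$ is an unramified twist of $\rho^\vee$.
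\end{Thm}

Let $A$ be the completion of $\cH$ at a maximal ideal of $\fZ$. It is Morita equivalent to the completed extension algebra of the simple equivariant perverse sheaves on a space of representations of a quiver of type $A$, compatibly with standard modules \cite[Thms. C and E]{Sol}. That algebra is affine quasi-hereditary, with an anti-involution given by Verdier duality \cite[Thm. C]{Kato}, \cite[Sects. 6 and 10]{Kle}. Explicitly:

\begin{Thm}\label{T:Kato}
One can number the standard modules $I_1,\dots,I_m$ of $A$ so that the following holds. Let $e_k\in A$ be an idempotent such that $Ae_k$ is the projective cover of the irreducible quotient of $I_k$. Put
\[
    \fa_k=\sum_{j\leq k}Ae_jA,\qquad \Delta_k=(A/\fa_{k-1})e_k,\qquad
    \Delta'_k=e_k(A/\fa_{k-1}),\qquad E_k=e_k\Delta_k.
\]
\begin{enumerate}
\item $E_k$ is a power series ring over $\C$, with one variable for each segment of $I_k$.
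\item $\Delta_k$ and $\Delta'_k$ are free $E_k$-modules of the same finite rank, and $\Delta_k\otimes_{E_k}\C\simeq I_k$.
\item Multiplication induces $\Delta_k\otimes_{E_k}\Delta'_k\simeq\fa_k/\fa_{k-1}$, and $\fa_m=A$.
\end{enumerate}
\end{Thm}

\vskip 10pt

\section{Proof of the main theorem I: spectral side}

The goal of this section is the following.

\begin{Prop}\label{P:Spec}
The $\C[T]$-module $\Jac\cW$ is free of rank one. The complex $\LL^R(\cL)$ is concentrated in degree $0$, and it is isomorphic to a subrepresentation $\cW^\circ\subset\cW$ with $\Jac\cW^\circ=\fw\cdot\Jac\cW$.
\end{Prop}

\subsection{Reduction to fixed loci}\label{SS:Red}

Let $p':\cY'\to\cX$ be the total space of the top row of (\ref{E:Square}). It is the zero locus of $1-\Phi$ in the total space of $U$, so its relative dualizing complex is trivial. Hence
\[
    p'_*\omega_{\cY'}\simeq\bigoplus_{k\geq0}\omega_{\cX}\otimes\Sym^k\big([U\to U]^\vee\big).
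\]
The scalar automorphisms of $V$ act with weight $-k$ on the $k$-th summand, and trivially on $\beta_*\cO$. So $\LL^R$ kills the summands with $k>0$, and $\LL^R(p'_*\omega_{\cY'})\simeq\cW$ by (\textbf{L.2}). The trace map of the closed immersion $\cY\to\cY'$ therefore gives a morphism
\begin{equation}\label{E:Trace}
    \LL^R(\cL)\lra\cW.
\end{equation}
We compute its effect on Jacquet modules. All of our stacks are products over $\rho$, and $\fw$ is the tensor product of the ideals attached to the factors. By the K\"unneth formula we may treat a single $\rho$.

From now on $U$ and $U'$ denote two copies of $\C^a\otimes\C^b$, with basis $E_{ij}$. We extend the action of $B$ to $B\times\mathbb{G}_m$ by letting $\mathbb{G}_m$ act on $\fn$, $U$ and $U'$ with weights $2$, $-1$ and $1$. For $\phi\in B$ put $\widetilde{\phi}=(\phi,\sq^{1/2})$. For $t\in T$, the element $\widetilde{t}$ acts on $E_{ij}$ by $u_{ij}$ in $U$, and by $\sq u_{ij}$ in $U'$. For a derived scheme $Z$ with an action of $B\times\mathbb{G}_m$, we form the derived fixed locus
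\[
    \Fix(Z)=\big\{(\phi,z)\in B\times Z~\big|~\widetilde{\phi}z=z\big\}\big/B.
\]
This construction commutes with fiber products. Put $E=\fn\times U$, and let $Z\subset E$ be the zero locus of the equivariant map
\[
    E\lra U',\qquad (N,f)\longmapsto Nf.
\]
Comparing with (\ref{E:Square}), we get
\[
    \cX_B=\Fix(\fn),\qquad \cX_B\times_{\cX}\cY'=\Fix(E),\qquad \cX_B\times_{\cX}\cY=\Fix(Z).
\]
By (\textbf{L.1}) and base change, $\Jac$ takes (\ref{E:Trace}) to the trace map
\[
    \kappa: M:=\RG\left(\Fix(Z),\omega\right)\lra\RG\left(\Fix(E),\omega\right).
\]

\begin{Lem}\label{L:Weight}
Let $B'=T'B'_u$ be a connected subgroup of $B$ with $T'\subset T$ and $B'_u\subset B_u$, and put $\fn'=\operatorname{Lie}B'_u$. Let $T''\subset T$ be a coset of $T'$ that normalizes $B'_u$. Let $E'\subset E$ be a subspace stable under $B'$ and under $\widetilde{t}$ for $t\in T''$. Put
\[
    \cZ=\big\{(\phi,z)\in T''B'_u\times E'~\big|~\widetilde{\phi}z=z\big\}\big/B'.
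\]
Suppose that a cocharacter $\mu$ of $T'$ has only positive weights on $\fn'$ and on $E'$. Then $\omega_{\cZ}\simeq\cO_{\cZ}$ and $\RG(\cZ,\cO)=\C[T'']$. Moreover $\RG(\cZ,Q)=0$ for every representation $Q$ of $B'$ on which $\mu$ has only negative weights.
\end{Lem}

\begin{proof}
Put $\fb'=\operatorname{Lie}B'$. The canonical bundle of $T''B'_u\times E'$ is $\det(\fb'\oplus E')^{-1}$. The equations contribute $\det E'$, the quotient by $B'$ contributes $\det\fb'$, and the virtual dimension is $0$. So $\omega_{\cZ}\simeq\cO_{\cZ}$.

Using the Koszul and Chevalley--Eilenberg complexes, we compute $\RG(\cZ,Q)$ by a complex with underlying space
\[
    \left(\C[T'']\otimes\Sym\fn'^*\otimes\wedge\fn'^*\otimes\Sym E'^*\otimes\wedge E'^*\otimes Q\right)^{T'}.
\]
Here $\mu$ acts trivially on $\C[T'']$, and with negative weights on $\fn'^*$ and $E'^*$. Both remaining claims follow.
\end{proof}

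The lemma applies with $B'=B$ and $E'=E$. So $\omega_{\Fix(E)}\simeq\cO$, and the target $\Jac\cW$ of $\kappa$ is $\C[T]$. Since $\Jac$ is exact and faithful, Proposition \ref{P:Spec} reduces to the following claim:
\begin{equation*}\label{E:Claim}\tag{$\dagger$}
    \text{$M$ lies in degree $0$, and $\kappa$ is an isomorphism of $M$ onto $\fw$.}
\end{equation*}

\subsection{Borel orbits}

By Gaussian elimination, every $B_u$-orbit in $U$ contains exactly one \emph{monomial} matrix, that is, one with at most one nonzero entry in each row and each column. So the $B$-orbits are represented by the monomial matrices $f$ with entries in $\{0,1\}$. Fix such an $f$, and call a position $(i,j)$
\begin{itemize}
\item \emph{occupied} if $f_{ij}=1$;
\item \emph{attacked} if some $(i',j)$ with $i'>i$, or some $(i,j')$ with $j'>j$, is occupied;
\item \emph{free} otherwise.
\end{itemize}
Then $\fn f$ is spanned by the attacked positions, and $\fb f$ by the attacked and the occupied ones. By uniqueness of the monomial matrix, the stabilizer of $f$ is $B_f=T_f^0B_{u,f}$, where $T_f^0$ and $B_{u,f}$ are its stabilizers in $T$ and $B_u$. For the same reason $\{\phi\in B\mid\widetilde{\phi}f=f\}=T_fB_{u,f}$, where
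\[
    T_f=\left\{t\in T~\big|~u_{ij}=1\text{ for all occupied }(i,j)\right\}.
\]
This is a coset of $T_f^0$. Put $\fn_f=\operatorname{Lie}B_{u,f}=\{N\in\fn\mid Nf=0\}$.

\begin{Lem}\label{L:Cochar}
There is a cocharacter $\mu$ of $T_f^0$ with only positive weights on $\fn_f$, and only negative weights on $U/\fb f$.
\end{Lem}

\begin{proof}
We give weights $\xi_i$ to the rows and $\eta_j$ to the columns, so that $E_{ij}$ has weight $\xi_i+\eta_j$. If $(i,j)$ is occupied, put $\xi_i=-i$ and $\eta_j=i$. For a zero row of $f$ put $\xi_i=-i-a$, and for a zero column put $\eta_j=-j$. This defines a cocharacter of $T_f^0$.

Let $X_{i'i}$ for $i'<i$ and $Y_{j'j}$ for $j'<j$ be the root vectors of $\fn$. Their weights are $\xi_{i'}-\xi_i$ and $\eta_{j'}-\eta_j$. The space $\fn_f$ is spanned by
\begin{itemize}
\item the $X_{i'i}$ for which row $i$ is zero;
\item the $Y_{j'j}$ for which column $j$ is zero;
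\item the $X_{i'i}-Y_{j'j}$ for which $(i',j)$ and $(i,j')$ are occupied.
\end{itemize}
Their weights are at least $i-i'$, at least $j-j'$, and equal to $i-i'$, respectively. All of these are positive.

Let $(i,j)$ be free. If row $i$ is zero, then $\xi_i+\eta_j\leq -i$. If column $j$ is zero, then both $\xi_i$ and $\eta_j$ are negative. Otherwise some $(i',j)$ is occupied, and $i'<i$ because $(i,j)$ is free. Then $\xi_i+\eta_j=i'-i<0$.
\end{proof}

Number the representatives $f_1=0,f_2,\dots,f_r$ so that each $Bf_1\cup\dots\cup Bf_k$ is closed. Let $M_k$ be the cohomology of $\omega_{\Fix(Z)}$ with support in the inverse image of this closed set. Thus $M_0=0$ and $M_r=M$. For $f=f_k$ put
\[
    e_f=\prod_{(i,j)\text{ free}}(1-u_{ij})\prod_{(i,j)\text{ attacked}}(1-\sq u_{ij})\in\C[T_f].
\]

\begin{Lem}\label{L:Strata}
Each $M_k$ lies in degree $0$. For $f=f_k$ there is an exact sequence of $\C[T]$-modules
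\[
    0\lra M_{k-1}\lra M_k\xrightarrow{\ g\ }\C[T_f]\lra0
\]
such that $\kappa(m)|_{T_f}=e_f\cdot g(m)$ for all $m\in M_k$.
\end{Lem}

\begin{proof}
Let $E^\circ\subset E$ and $Z^\circ\subset Z$ be the open parts lying over $Bf_k\cup\dots\cup Bf_r$. The smooth variety $C=B\times^{B_f}\fn_f$ is the reduced inverse image of $Bf$ in $Z^\circ$. So the cone of $M_{k-1}\to M_k$ is the cohomology of $\omega_{\Fix(Z^\circ)}$ with support in the closed substack $\Fix(C)$.

By \cite[Vol. II, Ch. 9, Sect. 5]{GR}, the infinitesimal neighborhoods of $\Fix(C)$ give this cohomology an exhaustive increasing filtration, with graded pieces
\begin{equation}\label{E:Graded}
    \RG\big(\Fix(C),\,\omega\otimes\Sym^d\mathcal{N}\big),\qquad d\geq0.
\end{equation}
Here $\mathcal{N}$ is the normal complex, that is, the relative tangent complex of $\Fix(C)\to\Fix(Z)$ shifted by $[1]$. It is the fiber of $1-\widetilde{\phi}$ on the pullback of the normal complex of $C$ in $Z$.

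The normal complex of $C$ in $Z$ is $[N_{C/E}\to U']$, in degrees $0$ and $1$. The normal bundle $N_{C/E}$ has the subbundle $\fn/\fn_f$, with quotient $U/\fb f$, and this subbundle maps isomorphically onto $\fn f\subset U'$. So the complex is quasi-isomorphic to
\[
    \left[U/\fb f\lra U'/\fn f\right].
\]
If $\widetilde{\phi}$ fixes $f$ in $U$, then it acts by the scalar $\sq\neq1$ on the subspace $\fb f/\fn f$ of $U'/\fn f$. This subspace therefore contributes nothing to $\mathcal{N}$. Hence $\mathcal{N}$ has a finite filtration whose graded pieces are shifts of the bundle attached to the $B_f$-representation $U/\fb f$.

The stack $\Fix(C)$ is the stack $\cZ$ of Lemma \ref{L:Weight} for $B'=B_f$, $T''=T_f$ and $E'=\fn_f$. By that lemma and Lemma \ref{L:Cochar}, the piece (\ref{E:Graded}) is $\C[T_f]$ for $d=0$, and vanishes for $d>0$. Induction on $k$ now gives the exact sequence.

It remains to compute the trace map $\omega_{\Fix(C)}\to\omega_{\Fix(E^\circ)}$ along the points $(t,0,f)$ with $t\in T_f$. Choose \'etale coordinates $(c,v)$ on $E$ near $(0,f)$ such that $C=\{v=0\}$. Near $(t,0,f)$, the two fixed loci are cut out in $B\times E$ by the equations
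\[
    \big(c(\widetilde{\phi}z)-c(z),\ v(z)\big)\qquad\text{and}\qquad
    \big(c(\widetilde{\phi}z)-c(z),\ v(\widetilde{\phi}z)-v(z)\big).
\]
Since $C$ is stable, $v(\widetilde{\phi}z)-v(z)=\Theta\, v(z)$ for a square matrix $\Theta$ of functions. The trace map is dual to the resulting map of Koszul complexes, so in local trivializations it is multiplication by $\det\Theta$. At $(t,0,f)$ we have
\[
    \det\Theta=\det\big(\widetilde{t}-1~\big|~N_{C/E}\big)=\pm e_f(t).
\]
Thus the $\C[T]$-linear map $g(m)\mapsto\kappa(m)|_{T_f}$ is multiplication by $e_f$ times a unit. We absorb the unit into $g$.
\end{proof}

\subsection{The image of the trace map}

We first note that $e_f$ is a product of distinct primes of $\C[T_f]$. Indeed, each factor has the form $1-\lambda\chi$ with $\lambda\in\C^\times$ and $\chi$ a primitive character. Two unoccupied positions give proportional characters only if they are $(i',j)$ and $(i,j')$, where $(i,j)$ and $(i',j')$ are occupied. Then $u_{i'j}u_{ij'}=1$ on $T_f$. We may assume that $i'<i$, so that $(i',j)$ is attacked. The first factor vanishes where $u_{i'j}=\sq^{-1}$, and the second where $u_{i'j}$ equals $1$ or $\sq$. So the two are distinct.

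In particular $e_f\neq0$. By Lemma \ref{L:Strata} and induction on $k$, the map $\kappa$ is injective.

Next we use supports. For $m\in M$, the function $\kappa(m)$ on $\Fix(E)$ vanishes outside $\Fix(Z)$. If $t$ lies on the wheel $u_{ij}=\sq u_{i'j}=1$, then $\widetilde{t}$ fixes $(X_{i'i},E_{ij})$, and $X_{i'i}E_{ij}\neq0$. So $\kappa(m)(t)=0$. The wheels of the other kind are treated in the same way. Thus $\kappa(M)\subset\fw$. Looking at the points $(t,0,f_l)$, we see likewise that $\kappa(M_k)$ vanishes on $T_{f_l}$ for all $l>k$.

Conversely, suppose that $h\in\fw$ vanishes on $T_{f_l}$ for all $l>k$, and put $f=f_k$. We claim that $e_f$ divides $h|_{T_f}$. Let $t\in T_f$ be a zero of the factor of $e_f$ at the position $(i,j)$.
\begin{itemize}
\item If $(i,j)$ is attacked, then $t$ lies on a wheel.
\item If $(i,j)$ is free, then $\widetilde{t}$ fixes $f+E_{ij}$. By Lemma \ref{L:Cochar}, the points $f+\lambda E_{ij}$ with $\lambda\neq0$ lie in a single orbit $Bf_l$. The closure of this orbit contains $f$. The orbit is not $Bf$, because $E_{ij}\notin\fb f$. So $l>k$. Since $\widetilde{t}$ preserves the $B_u$-orbit of $f+E_{ij}$, it fixes the unique monomial matrix in that orbit. Hence $t\in T_{f_l}$.
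\end{itemize}
In both cases $h(t)=0$, and the claim follows.

By Lemma \ref{L:Strata}, there is then some $m\in M_k$ such that $h-\kappa(m)\in\fw$ vanishes on $T_{f_l}$ for all $l\geq k$. We start with any $h\in\fw$ and $k=r$, and repeat this step. Since $T_{f_1}=T$, we arrive at $h\in\kappa(M)$. This proves (\ref{E:Claim}), and with it Proposition \ref{P:Spec}.

\vskip 10pt

\section{Proof of the main theorem II: automorphic side}\label{S:Aut}

We now show that $S\simeq\cW^\circ$.

\subsection{Unfolding in families}

Let $\Pi$ be a smooth representation of $G$, and let $\Pi'$ be its space of Whittaker coinvariants for the factor $G_{n+1}$ alone. By \cite[Sect. 3]{BZ}, the bottom piece of the Bernstein--Zelevinsky filtration is a functorial $H$-subrepresentation $(\ind_{N_n}^{G_n}\psi)\otimes\Pi'$ of $\Pi$, where $\psi$ is a generic character. Its space of $H$-coinvariants is $\Wh(\Pi)$. So there is a natural map $\Wh(\Pi)\to H_0(H,\Pi)$, or equivalently a map
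\[
    \iota:\cW\lra S.
\]
On the bottom piece, the Rankin--Selberg integral at $s=\frac12$ has compactly supported integrand. By construction, it agrees there with the Whittaker functional on $\Wh(\Pi)$ up to a nonzero constant.

Fix a standard datum $\delta$. We twist each $\delta_\alpha$ by $\nu^{s_\alpha}$ and each $\delta'_\gamma$ by $\nu^{s'_\gamma}$, and put $z_\alpha=q^{-s_\alpha}$ and $z'_\gamma=q^{-s'_\gamma}$. Let $R$ be the ring of Laurent polynomials in these variables, and let $\widehat{R}$ be its completion at the point $z=1$. Write $\delta_z$ for the twisted datum, and $I_R$ for the family of the representations $I(\delta_z)$. As an $\cH$-module, $I_R$ is free of finite rank over $R$. Put $\widehat{I}=I_R\otimes_R\widehat{R}$.

The $R$-module $\Wh(I_R)$ is invertible, hence free. Choosing a generator, we obtain a pairing
\[
    \langle\ ,\ \rangle_\delta:\cW\times I_R\lra\cW\otimes_{\cH}I_R=R.
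\]
We denote the image of $D$ in $R$ again by $D$. It is a product of nonzero Laurent polynomials in the $z_\alpha z'_\gamma$. Up to a unit, it is the product of the $L(\frac12,\rho_1\times\rho_2)^{-1}$, where $\rho_1$ and $\rho_2$ run over the two supercuspidal supports of $I(\delta_z)$. By Theorem \ref{T:JPSS}, we therefore have
\[
    d_\delta=L\left(\tfrac12,\delta_z\right)^{-1}\in R,\qquad c_\delta=D/d_\delta\in R.
\]

\begin{Lem}\label{L:Unfold}
The $\widehat{R}$-module $S\otimes_{\cH}\widehat{I}$ is free of rank one, and the map $\cW\otimes_{\cH}\widehat{I}\to S\otimes_{\cH}\widehat{I}$ induced by $\iota$ is multiplication by $d_\delta$ times a unit.
\end{Lem}

\begin{proof}
The derived tensor product of $S$ and $I_R$ is a bounded above complex of finitely generated projective $R$-modules. By Theorem \ref{T:Chan}, its fiber at $1$ is $\C$ in degree $0$. So $S\otimes_{\cH}I_R$ is free of rank one on a Zariski neighborhood $\Omega$ of $1$, and there $\iota$ is multiplication by a function $d$. After shrinking $\Omega$, we may assume that $\delta_z$ is a standard datum for all $z\in\Omega$.

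Fix $z\in\Omega$, and restrict to the curve obtained by twisting the $G_n$-factor of $I(\delta_z)$ by $\nu^s$. Let $O$ be the local ring of this curve at $s=0$. By Theorem \ref{T:JPSS}, the integral $Z(\frac12+s,\cdot)$ maps the free rank one module $S\otimes_{\cH}I_R\otimes_RO$ onto $L(\frac12+s,\delta_z)O$. This map is thus an isomorphism, and it takes the image of $\iota$ onto $O$. So $d$ and $d_\delta$ vanish to the same order at $z$ along the curve.

In particular $d$ and $d_\delta$ have the same zeros in $\Omega$. These form hypersurfaces $z_\alpha z'_\gamma=\text{const}$, which are transversal to our curves. Hence $d$ and $d_\delta$ have the same divisor on $\Omega$.
\end{proof}

\subsection{Gluing the standard modules}

\begin{Lem}\label{L:Glue}
Multiplication by $D$ is injective on $\cW$ and on $S$, and $\iota$ induces an isomorphism $\cW[D^{-1}]\simeq S[D^{-1}]$. Let $M$ be $\cW$ or $S$, and let $m\in M[D^{-1}]$. Then $m$ lies in $M$ if and only if, for every standard datum and every $v\in\widehat{I}$, the element $m\otimes v$ of $(M\otimes_{\cH}\widehat{I})[D^{-1}]$ lies in $M\otimes_{\cH}\widehat{I}$.
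\end{Lem}

\begin{proof}
Both modules are finite over $\fZ$, so all the assertions can be checked after completion at each maximal ideal of $\fZ$. We thus regard $M$ as a right $A$-module, and use the notation of Theorem \ref{T:Kato}.

\vskip 5pt

\textit{Step 1.} Let $\widehat{I}$ be the family through $I_k$. By Nakayama's lemma, $e_j\widehat{I}=0$ for $j<k$, and $e_k\widehat{I}$ is free of rank one over $\widehat{R}$. The action on this line gives a $\fZ$-algebra map $E_k\to\widehat{R}$, and a generator of the line gives a map
\[
    \Delta_k\otimes_{E_k}\widehat{R}\lra\widehat{I}.
\]
This is an isomorphism, since it is one on closed fibers. The ring $\widehat{R}$ is finite over the completion of $\fZ$, hence over $E_k$. Both rings are regular local of the same dimension, so $E_k\to\widehat{R}$ is faithfully flat.

\vskip 5pt

\textit{Step 2.} By Theorem \ref{T:Chan}, or by exactness of $\Wh$, the derived tensor product of $M$ and $I_k$ is $\C$ in degree $0$. Hence $\Tor_i^A(M,\Delta_k)=0$ for $i>0$, and $M(k)=M\otimes_A\Delta_k$ is free of rank one over $E_k$. By Theorem \ref{T:Kato}(3), each left module $A/\fa_k$ is filtered by copies of the $\Delta_j$. It follows that $M\otimes_A\fa_k=M\fa_k$, and that
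\begin{equation}\label{E:Layer}
    M\fa_k/M\fa_{k-1}\simeq M(k)\otimes_{E_k}\Delta'_k.
\end{equation}
This is a free module over the domain $E_k$, in which $D\neq0$. So $D$ is injective on $M$.

By Lemma \ref{L:Unfold} and faithful flatness, $\iota$ acts on the $k$-th layer by an element of $E_k$ that divides $D$. So $\iota$ is injective, and its cokernel is killed by a power of $D$.

\vskip 5pt

\textit{Step 3.} The action map $\Delta'_k\times\widehat{I}\to e_k\widehat{I}=\widehat{R}$ defines a map of right $A$-modules
\[
    \theta:\Delta'_k\otimes_{E_k}\widehat{R}\lra\Hom_{\widehat{R}}\big(\widehat{I},\widehat{R}\big).
\]
Its source and target are free $\widehat{R}$-modules of the same rank. We claim that $\det\theta$ is prime to $D$.

By \cite[Thm. 9.7]{Zel}, for $z$ near $1$ the representation $I(\delta_z)$ is irreducible outside the hypersurfaces $z_\alpha=z_{\alpha'}$ and $z'_\gamma=z'_{\gamma'}$. So the map $\cH\otimes R\to\End_R(I_R)$ is surjective there. Every prime factor of $D$ in $\widehat{R}$ has the form $z_\alpha z'_\gamma-1$. Hence $\widehat{I}$ is irreducible over the residue field of such a prime. Over that field $\theta$ is nonzero, since $\theta(e_k)$ takes the value $1$. So it is surjective, and the claim follows.

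\vskip 5pt

\textit{Step 4.} The condition in the lemma is clearly necessary. For the converse, let $m\in M$ and $e\geq0$ be such that $m\otimes v$ is divisible by $D^e$, for all standard data and all $v$. We show by descending induction on $k$ that $m\in D^eM+M\fa_k$.

We may assume that $m\in M\fa_k$. Let $\overline{m}$ be its image in (\ref{E:Layer}), which we identify with $\Delta'_k$. For the family through $I_k$ we have $m\otimes v=\theta(\overline{m})(v)$. Thus $D^e$ divides $\theta(\overline{m})$. By Step 3, $D^e$ divides $\overline{m}$ in $\Delta'_k\otimes_{E_k}\widehat{R}$, and by faithful flatness it divides $\overline{m}$ in $\Delta'_k$. So $m\in D^eM+M\fa_{k-1}$. At $k=0$ we get $m\in D^eM$, as required.
\end{proof}

We use $\iota$ to regard $S$ as a submodule of $\cW[D^{-1}]$. Lemma \ref{L:Unfold} then says that $S\otimes_{\cH}\widehat{I}=d_\delta^{-1}\widehat{R}$. Applying Lemma \ref{L:Glue} first to $S$ and then to $\cW$, we obtain
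\begin{equation*}\label{E:DS}\tag{$\ddagger$}
    S\simeq DS=\big\{m\in\cW~\big|~\langle m,I_R\rangle_\delta\subset c_\delta\widehat{R}\ \text{ for every standard datum }\delta\big\}.
\end{equation*}

\subsection{Comparison of the two sides}

We prove that $DS=\cW^\circ$. The pairing $\langle\ ,\ \rangle_\delta$ amounts to a map $\cW\to J_R$, where $J_R$ is the family of the contragredients $I(\delta_z)^\vee$. This map is nonzero at every point $z$.

Each essentially square integrable representation embeds in the product of the members of its segment, listed by decreasing exponent. So $J_R$ embeds in $\Ind_P\tau_R$, where $\tau_R$ is a family of supercuspidal representations. The ring $\C[T]$ acts on $\tau_R$ through a morphism
\[
    t_\delta:\Spec R\lra T.
\]
Under $t_\delta$, the segment of $\delta_\alpha^\vee$ occupies consecutive coordinates $x_{i_0},\dots,x_{i_1}$, with $x_{i+1}=\sq x_i$. The same holds for $\delta'^\vee_\gamma$ and the coordinates $y_j$.

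We can now make $c_\delta$ explicit. The $L$-factor at $\frac12$ of the contragredients of the supercuspidal representations with coordinates $x_i$ and $y_j$ is $(1-(\sq u_{ij})^{-1})^{-1}$. The member of the segment of $\delta_\alpha$ with the largest exponent corresponds to $x_{i_1}$. So by Theorem \ref{T:JPSS}, $c_\delta$ is a unit times a product of factors $c_{\alpha\gamma}$, one for each pair of segments belonging to the same $\rho$. If the segment of $\delta_\alpha$ is at least as long as that of $\delta'_\gamma$, then
\begin{equation}\label{E:c}
    c_{\alpha\gamma}=\prod_{i_0\leq i<i_1}\ \prod_j\ t_\delta^*\left(1-\sq u_{ij}\right),
\end{equation}
where $j$ runs over the coordinates of the second segment. Otherwise the roles of $i$ and $j$ are exchanged.

\begin{Lem}\label{L:Divide}
For every $h\in\fw$, the element $c_\delta$ divides $t_\delta^*h$ in $R$.
\end{Lem}

\begin{proof}
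The factor $c_{\alpha\gamma}$ is a nonzero Laurent polynomial in $z_\alpha z'_\gamma$. So these factors are pairwise coprime, and it suffices to treat one of them. By symmetry we may assume that it is given by (\ref{E:c}).

Let $T^\flat\subset T$ be defined by the equations $x_{i+1}=\sq x_i$ for $i_0\leq i<i_1$. On $T^\flat$ we have $\sq u_{ij}=u_{i+1,j}$ for these $i$. So each hypersurface $\sq u_{ij}=1$ of $T^\flat$ occurring in (\ref{E:c}) lies in a wheel. The $y_j$ are independent coordinates on $T^\flat$, so these hypersurfaces are reduced and distinct. The product of their equations therefore divides $h|_{T^\flat}$. The lemma follows, since $t_\delta$ factors through $T^\flat$.
\end{proof}

\textit{The inclusion $\cW^\circ\subset DS$.} Fix $\delta$, and consider the composite
\[
    \cW\lra J_R/c_\delta J_R\hookrightarrow\Ind_P\left(\tau_R/c_\delta\tau_R\right).
\]
The second map is injective because, before induction, it is obtained by tensoring an injection with $R/c_\delta R$ over $\C$. By Frobenius reciprocity, the composite corresponds to a $\C[T]$-linear map $\Jac\cW\to\tau_R/c_\delta\tau_R$. By Lemma \ref{L:Divide}, the ideal $\fw$ kills the target. So the composite vanishes on $\cW^\circ$. Hence $\langle\cW^\circ,I_R\rangle_\delta\subset c_\delta R$, and (\ref{E:DS}) gives the inclusion.

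\vskip 5pt

\textit{The inclusion $DS\subset\cW^\circ$.} We must show that the ideal $\Jac(DS)\subset\C[T]$ vanishes on every wheel. By symmetry we consider the wheel $u_{ij}=\sq u_{i'j}=1$, and it suffices to treat a general point $t$ of it.

At such a point, the only linked pair among the factors of $\tau_t$ is the one with coordinates $x_{i'}$ and $x_i$. It occurs in the order of decreasing exponent. So $\Ind_P\tau_t$ has an irreducible generic subrepresentation $J$, which has one segment of length two, its other segments being of length one. Write $J^\vee=I(\delta)$. By (\ref{E:c}), the element $c_\delta$ vanishes at $z=1$. So by (\ref{E:DS}), the nonzero map
\[
    \cW\lra J\subset\Ind_P\tau_t,
\]
obtained by specializing $\cW\to J_R$, kills $DS$. Under (\ref{E:Frob}), this map corresponds to a nonzero multiple of evaluation at $t$. Hence $\Jac(DS)$ vanishes at $t$.

\vskip 5pt

Combining the two inclusions with Proposition \ref{P:Spec}, we get
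\[
    S\simeq DS=\cW^\circ\simeq\LL^R(\cL).
\]

For the uniqueness, let $\varphi$ be an endomorphism of $\cW^\circ$. It acts on $\fw$ by a rational function $h$, and $h\in\C[T]$ because $\C[T]$ is integrally closed. For general $t$, the representation $\Ind_P\tau_t$ is irreducible and depends only on the image of $t$ in $\Spec\fZ$. By (\ref{E:Frob}), $\varphi$ acts by $h(t)$ on the line $\Hom_G(\cW^\circ,\Ind_P\tau_t)$. So $h\in\fZ$, and $\varphi=h$ because $\Jac$ is faithful. Thus $\End_G(S)=\fZ$, and Theorem \ref{T:Main} is proved.

\vskip 10pt

\section{Proof of the branching formulas}

We deduce Corollary \ref{C:Branching}. From now on $S$ again denotes all of $C_c^\infty(H\backslash G)$.

Let $G'$ be $G$ or $G_{n+1}$. An irreducible representation $\Pi$ of $G'$ has a finite resolution by finitely generated projective representations, and
\[
    \RHom_{G'}\left(\Pi,C_c^\infty(G')\right)\simeq\widehat{\Pi}^\vee[-d(\Pi)]
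\]
by \cite{SS,BBK}. Hence, functorially in a smooth representation $M$ of $G'$,
\begin{equation}\label{E:Dual}
    M\otimes^{\mathrm{L}}_{G'}\Pi\simeq\RHom_{G'}\big(\widehat{\Pi}^\vee,M\big)[d(\Pi)].
\end{equation}

For part (1), take $G'=G$, $M=S$ and $\Pi=\pi\boxtimes\sigma^\vee$. We get
\[
    H_i\left(H,\pi\boxtimes\sigma^\vee\right)\simeq
    \Ext_G^{d(\pi)+d(\sigma)-i}\left(\widehat{\pi}^\vee\boxtimes\widehat{\sigma},S\right).
\]
The left side is finite dimensional, and its dual is $\Ext^i_{G_n}(\pi,\sigma)$. Theorem \ref{T:Main} identifies the right side with the required Ext space on $\cX$.

For part (2), note that $S\simeq C_c^\infty(G_{n+1})$, so that $S\otimes^{\mathrm{L}}_{G_{n+1}}\pi\simeq\pi|_{G_n}$. We apply (\ref{E:Dual}) with $G'=G_{n+1}$, and then the functor $\RHom_{G_n}(\sigma,-)$. This gives
\[
    \RHom_{G_n}(\sigma,\pi)\simeq\RHom_G\left(\widehat{\pi}^\vee\boxtimes\sigma,S\right)[d(\pi)],
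\]
and Theorem \ref{T:Main} again finishes the proof.

\vskip 15pt

\begin{thebibliography}{FHHSY}

\bibitem[AAG]{AAG} A.~Aizenbud, N.~Avni and D.~Gourevitch, \emph{Spherical pairs over close local fields}, Comment. Math. Helv. 87 (2012).

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm and D.~Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. 235 (2024).

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BBK]{BBK} J.~Bernstein, R.~Bezrukavnikov and D.~Kazhdan, \emph{Deligne--Lusztig duality and wonderful compactification}, Selecta Math. 24 (2018).

\bibitem[BZ]{BZ} J.~Bernstein and A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[BFGT]{BFGT} A.~Braverman, M.~Finkelberg, V.~Ginzburg and R.~Travkin, \emph{Mirabolic Satake equivalence and supergroups}, Compos. Math. 157 (2021).

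\bibitem[Cha1]{Chan23} K.~Y.~Chan, \emph{Ext-multiplicity theorem for standard representations of $(\GL_{n+1},\GL_n)$}, Math. Z. 303 (2023); arXiv:2104.11528.

\bibitem[Cha2]{ChanQ} K.~Y.~Chan, \emph{Quotient branching law for $p$-adic $(\GL_{n+1},\GL_n)$ I: generalized Gan--Gross--Prasad relevant pairs}, arXiv:2212.05919.

\bibitem[CS1]{CS19} K.~Y.~Chan and G.~Savin, \emph{Bernstein--Zelevinsky derivatives: a Hecke algebra approach}, Int. Math. Res. Not. (2019), 731--760.

\bibitem[CS2]{CS21} K.~Y.~Chan and G.~Savin, \emph{A vanishing Ext-branching theorem for $(\GL_{n+1}(F),\GL_n(F))$}, Duke Math. J. 170 (2021).

\bibitem[Che]{Chen} R.~Chen, \emph{Ext-analogues of Gan--Gross--Prasad models vanish for tempered representations}, arXiv:2303.12619.

\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi and S.~Yanagida, \emph{A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials}, J. Math. Phys. 50 (2009).

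\bibitem[FW]{FW} T.~Feng and J.~Wang, \emph{Geometric Langlands duality for periods}, Geom. Funct. Anal. (2025).

\bibitem[FGT]{FGT} M.~Finkelberg, V.~Ginzburg and R.~Travkin, \emph{Lagrangian subvarieties of hyperspherical varieties}, Geom. Funct. Anal. (2025).

\bibitem[GR]{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived algebraic geometry}, Vols. I and II, Math. Surveys Monogr. 221, Amer. Math. Soc., 2017.

\bibitem[Hel]{Hel} E.~Hellmann, \emph{On the derived category of the Iwahori--Hecke algebra}, Compos. Math. 159 (2023).

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[Kat]{Kato} S.~Kato, \emph{An algebraic study of extension algebras}, Amer. J. Math. 139 (2017); arXiv:1207.4640.

\bibitem[Kle]{Kle} A.~Kleshchev, \emph{Affine highest weight categories and affine quasihereditary algebras}, Proc. Lond. Math. Soc. 110 (2015).

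\bibitem[Neg]{Neg} A.~Negu\c{t}, \emph{Shuffle algebras for quivers and wheel conditions}, J. Reine Angew. Math. 795 (2023).

\bibitem[Pra1]{Pra18} D.~Prasad, \emph{Ext-analogues of branching laws}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[Pra2]{Pra23} D.~Prasad, \emph{Homological aspects of branching laws}, arXiv:2302.03492.

\bibitem[Qad]{Qad} M.~S.~Qadri, \emph{Non-tempered Ext branching laws for the $p$-adic general linear group}, Int. Math. Res. Not. (2025).

\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[Sol]{Sol} M.~Solleveld, \emph{Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture}, J. Algebra (2025); arXiv:2106.03196.

\bibitem[TL]{TL} Y.~Takaya and M.~Lin, \emph{Categorification of local relative Langlands duality}, arXiv:2601.02258.

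\bibitem[Zel]{Zel} A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[Zha]{Zhao} Y.~Zhao, \emph{The Feigin--Odesskii wheel conditions and sheaves on surfaces}, preprint, 2019.

\end{thebibliography}

\end{document}
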